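\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{example}{\bf Example}[section]
\newtheorem{remark}{\bf Remark}[section]
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Path space chaos for viscous vortices]{The size of chaos on path space for viscous point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60F05, 60H30, 76D17.}
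\keywords{point vortices, Navier--Stokes equation, propagation of chaos, total variation, likelihood ratios, Brownian windings.}

\begin{abstract}
We study $N$ Brownian point vortices on the two-dimensional torus, with the exact Biot--Savart interaction, arbitrary positive viscosity, circulations of either sign, and independent initial positions with smooth positive densities. We prove that propagation of chaos holds in total variation for entire trajectories, and we determine for how many trajectories it holds. The law of $k$ paths is asymptotically the mean field product law if and only if $k=o(\sqrt N)$, although positions at a fixed time are known to be chaotic for all $k=o(N)$. For $k$ of order $\sqrt N$ we identify the limit of the likelihood ratio, and we express the limiting distance as an integral of a Bessel function. For uniform initial positions and fixed $k\ge2$, the distance is asymptotic to an explicit multiple of $(\log N)/N$.
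\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the trajectories of a large system of viscous point vortices. Each of $N$ vortices is carried by the velocity field of the others and is perturbed by its own Brownian motion. The system underlies the random vortex method for the two-dimensional Navier--Stokes equation \cite{Chorin}. It is also a standard test case for propagation of chaos \cite{Sznitman91} with singular forces, since the Biot--Savart kernel $K$ has size $1/|x|$, which is critical under Brownian scaling.

Weak propagation of chaos for the trajectories is due to Osada \cite{Osada86} and, for general viscosity and circulations, to Fournier, Hauray and Mischler \cite{FHM}. Much more is known about the positions at a fixed time. Convergence in entropy is proved in \cite{FHM}. Jabin and Wang \cite{JW} bound the relative entropy of $k$ positions by $O(k/N)$, so that any $k=o(N)$ positions are asymptotically independent in total variation. Their estimate has been extended to mixed signs \cite{Wynter}, to unbounded time intervals \cite{GLM} and to the whole plane \cite{FW}. It has been sharpened to $O(k^2/N^2)$ at large viscosity \cite{SWang}, and Gaussian fluctuations are obtained in \cite{WZZ}.

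For regular interactions such strong statements hold for whole paths as well. The admissible range of $k$, called the \emph{size of chaos} (cf.\ \cite{PPS}), again includes all $k=o(N)$ \cite{BZ}, and Lacker \cite{Lacker} obtains the sharp total variation rate $k/N$ on path space. Girsanov's theorem has also been applied to singular kernels \cite{JTT,Tomasevic,HRZ}, and the path space entropy method has recently been used for planar Coulomb particles with memory \cite{Memory}. Arguments of this kind need the interaction to have finite mean energy along independent paths. For two independent Brownian motions $X_1,X_2$ with uniform starting points, however,
\begin{equation}\label{eq:infinite}
\E\int_0^T|K(X_1(t)-X_2(t))|^2\,dt=\infty .
\end{equation}
This leaves two questions. Are vortex trajectories chaotic in total variation, and if so, what is the size of chaos? We know of no earlier answer to the first question, even for a single trajectory.

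\subsection{Informal overview of the results and the proofs}

We answer both questions on the torus, for smooth positive initial densities. Theorem \ref{thm:reduce} shows that, as far as the paths of $k=o(N)$ observed vortices are concerned, all other vortices may be replaced by their mean field. Theorem \ref{thm:main} shows that the direct interaction among the observed vortices is negligible exactly when $k=o(\sqrt N)$. For identical vortices with limiting vorticity $\omega$ and $k/\sqrt N\to\theta$, the total variation distance from the product law converges to
\[
\frac2\pi\int_0^{\lambda/2}\mathsf K_0(s)\,ds,\qquad \lambda=\frac{\theta^2}{2}\int_0^T\|\omega_t\|_{L^2}^2\,dt,
\]
where $\mathsf K_0$ is the modified Bessel function of the second kind. In particular the rate $k/N$ is false on path space. For comparison, Duerinckx and Jabin \cite{DJ} have recently computed the limiting distance for fixed-time marginals of a class of singular Newtonian systems. There the transition occurs at $k\asymp N$ and is Gaussian.

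The threshold $\sqrt N$ has a simple explanation. A pair of paths changes the likelihood by a factor of order one when the integral in \eqref{eq:infinite} is of order $N^2$. This typically happens through an approach to distance $e^{-cN}$, which has probability of order $1/N$, and there are about $k^2/2$ observed pairs.

The same count shows where the difficulty lies. Each observed vortex has of order one such encounters with the \emph{unobserved} vortices. Hence the change of measure that removes their influence is far from trivial, and it becomes negligible only after the unobserved paths are averaged out. We use a partial Girsanov transform, as in \cite{JTT}, and compute the second moment of the averaged density with two copies of the unobserved system, a device familiar from directed polymers \cite{Bolthausen}. This replaces the nonintegrable function $|x-z|^{-2}$ by the product $|x-z|^{-1}|x-z'|^{-1}$. The key estimate, Lemma \ref{lem:form}, bounds the resulting potential in terms of Fisher information, with a factor $k/N$. It spends half a derivative on each copy. The Fisher information is then controlled by the entropy argument of \cite{JW}, applied to a controlled diffusion.

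For the observed pairs we find the joint limit of the martingale and the quadratic variation in the Girsanov exponent. This scheme is due to \cite{Sznitman84,ST}; see \cite{BBW} for a version with an additional, conditionally Gaussian term. In those works the limit involves double Wiener integrals, and \eqref{eq:infinite} rules out that description here. We instead pair the Girsanov martingale with a second local martingale, built from the logarithmic energy, so that the two are almost a time-changed planar Brownian motion. The second one ends near its minimum, at an almost deterministic level, and so the quadratic variation is almost a Brownian passage time. This is a many-particle form of the martingale proof \cite{Durrett} of Spitzer's law for windings \cite{Spitzer}. The link between the mean of a strict local martingale and the tail of its quadratic variation is also classical \cite{ELY}.

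\subsection{Organization}

Section \ref{sec:model} describes the vortex system and our assumptions. The results are stated in Sections \ref{sec:poc} and \ref{sec:size}. Section \ref{sec:prelim} collects elementary estimates, whose proofs are in the Appendix. Theorem \ref{thm:reduce} is proved in Section \ref{sec:pf1}. Its corollary and Theorem \ref{thm:main} are proved in Section \ref{sec:pf2}.

\subsection{Notation}

Let $\Tb\doteq\Rb^2/\mathbb Z^2$, let $|x|$ be the distance from $x\in\Tb$ to $0$, and put $[N]\doteq\{1,\dots,N\}$. We write $x_{ij}\doteq x_i-x_j$. The time horizon $T\in(0,\infty)$ and the viscosity $\nu>0$ are fixed. For probability measures $P,Q$ let $\TV(P,Q)\doteq\sup_A|P(A)-Q(A)|$. Let $\chi^2(P|Q)\doteq\int(dP/dQ)^2dQ-1$ if $P\ll Q$, and $\chi^2(P|Q)\doteq\infty$ otherwise. Then $2\TV\le\sqrt{\chi^2}$ and
\begin{equation}\label{eq:chivar}
1+\chi^2(P|Q)=\sup_\varphi\Big\{2\int\varphi\,dP-\int\varphi^2\,dQ\Big\},
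\end{equation}
where $\varphi$ ranges over bounded measurable functions. Convergence in law is written $\Rightarrow$, and $a_N\sim b_N$ means $a_N/b_N\to1$. The letter $\kappa$ stands for a finite constant that may change from line to line. It depends only on $\nu$, $T$ and the number $L$ in Condition \ref{cond:main}; any further dependence is shown by a subscript.

\section{Model}\label{sec:model}

\subsection{Biot--Savart kernel}

Let $G$ be the mean zero solution of $-\Delta G=\delta_0-1$ on $\Tb$. It is even, bounded below and smooth away from $0$, and $G(x)+\frac1{2\pi}\log|x|$ is smooth near $0$. The Biot--Savart kernel is $K\doteq(\partial_2G,-\partial_1G)$. It satisfies
\begin{equation}\label{eq:K}
\operatorname{div}K=0,\qquad K\cdot\nabla G=0,\qquad |K(x)|=|\nabla G(x)|\le\kappa/|x|.
\end{equation}

\subsection{Interacting vortex system}

For each $N$ we are given circulations $m_1,\dots,m_N\in\Rb$ and probability densities $\rho_{1,0},\dots,\rho_{N,0}$ on $\Tb$. Both may depend on $N$. The vortices solve
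\begin{equation}\label{eq:system}
dX_i=\frac1N\sum_{j\ne i}m_jK(X_{ij})\,dt+\sqrt{2\nu}\,dB_i,\qquad i\in[N].
\end{equation}
Here $X_i(0)$ has density $\rho_{i,0}$, and all initial positions and planar Brownian motions $B_i$ are independent. There are almost surely no collisions, and the solution is unique (cf.\ \cite{Osada85}; see Lemma \ref{lem:collision}). The following assumption is in force throughout.

\begin{condition}\label{cond:main}
There is $L\in[1,\infty)$ such that, for all $N$ and $i\in[N]$,
\[
L^{-1}\le|m_i|\le L,\qquad \rho_{i,0}\in C^\infty(\Tb),\qquad\rho_{i,0}\ge L^{-1},\qquad\|\rho_{i,0}\|_{C^3}\le L .
\]
\end{condition}

Let $\omega$ solve the Navier--Stokes equation in vorticity form,
\[
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad\omega_0=\frac1N\sum_{i}m_i\rho_{i,0}.
\]
The mean field trajectories are the independent diffusions
\begin{equation}\label{eq:mf}
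dX_i=u_t(X_i)\,dt+\sqrt{2\nu}\,dB_i,
\end{equation}
with the same initial laws. Their densities $\rho_i=\rho_{i,t}$ solve $\partial_t\rho_i+u\cdot\nabla\rho_i=\nu\Delta\rho_i$, so that $\omega=N^{-1}\sum_im_i\rho_i$. By the maximum principle and classical regularity theory in two dimensions, these functions are smooth, and on $[0,T]$
\begin{equation}\label{eq:reg}
L^{-1}\le\rho_{i,t}\le L,\qquad\|\rho_{i,t}\|_{C^2}+\|u_t\|_{C^1}\le\kappa .
\end{equation}

For a nonempty set $S\subset[N]$, denote by $P_S$ and $\bar P_S$ the laws of $X_S\doteq(X_i)_{i\in S}$ on $C([0,T]:\Tb^S)$ under \eqref{eq:system} and \eqref{eq:mf}, respectively. We always write $k\doteq|S|$.

\begin{example}[\bf Identical vortices]\label{eg:id}
If $m_i=1$ and $\rho_{i,0}=\omega_0$ for all $i$, then $\rho_i=\omega$, and $\bar P_S$ is the $k$-fold product of the usual McKean--Vlasov law.
\end{example}

\begin{example}[\bf Signed vorticity]
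Let $\omega_0$ be any smooth function with mean zero, and let $N$ be even. Give half of the vortices the circulation $m\doteq1+2\|\omega_0\|_\infty$ and the other half $-m$. The choice $\rho_{i,0}=1+\omega_0/m_i$ satisfies Condition \ref{cond:main} and produces the initial vorticity $\omega_0$.
\end{example}

\begin{example}[\bf Uniform data]\label{eg:unif}
We call the data \emph{uniform} if $\rho_{i,0}\equiv1$ for all $i$. Then $u=0$ and $\rho_i\equiv1$. Since \eqref{eq:system} preserves Lebesgue measure, the positions at each fixed time are exactly independent. The trajectories are not.
\end{example}

We compare $P_S$ with $\bar P_S$ in two steps.
\begin{enumerate}[\upshape(i)]
\item In Section \ref{sec:poc} we eliminate the vortices outside $S$, and obtain propagation of chaos in total variation with a rate.
\item In Section \ref{sec:size} we compute the effect of the interaction within $S$, and obtain the asymptotic value of $\TV(P_S,\bar P_S)$.
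\end{enumerate}

\section{Propagation of chaos in total variation}\label{sec:poc}

Let $Q_S$ be the law of the \emph{reduced system}
\begin{equation}\label{eq:reduced}
dX_i=\Big[v_S(t,X_i)+\frac1N\sum_{j\in S\setminus\{i\}}m_jK(X_{ij})\Big]dt+\sqrt{2\nu}\,dB_i,\qquad i\in S,
\end{equation}
where $v_S\doteq N^{-1}\sum_{j\notin S}m_jK*\rho_j$ and the initial law is as before.

\begin{theorem}\label{thm:reduce}
There are $c,C\in(0,\infty)$, depending only on $\nu,T,L$, such that
\[
\chi^2(P_S|Q_S)\le Ck/N\qquad\text{whenever }k\le cN.
\]
For uniform data the right side can be replaced by $Ck^2/N^2$.
\end{theorem}

The proof is in Section \ref{sec:pf1}. Combined with an estimate for the reduced system, the theorem yields the following bound, proved in Section \ref{sec:complete}.

\begin{corollary}\label{cor:poc}
For all $N$ and all nonempty $S\subset[N]$,
\[
\TV(P_S,\bar P_S)\le\kappa\bigg[\sqrt{\frac kN}+\frac{k^2}N\log\Big(2+\frac N{k^2}\Big)\bigg].
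\]
\end{corollary}

\section{Likelihood ratios and the size of chaos}\label{sec:size}

\subsection{The limit profile}

Define
\[
\sigma_{ij}\doteq\Big(\frac{m_i^2+m_j^2}2\Big)^{1/2},\qquad
\lambda_S\doteq\frac1N\sum_{i,j\in S,\ i<j}\sigma_{ij}\int_0^T\!\!\int_\Tb\rho_{i,t}\rho_{j,t}\,dx\,dt .
\]
In Example \ref{eg:id} we have $\lambda_S=\frac{k(k-1)}{2N}\int_0^T\|\omega_t\|_{L^2}^2dt$. In general, by \eqref{eq:reg},
\begin{equation}\label{eq:lambda}
\kappa^{-1}k(k-1)/N\le\lambda_S\le\kappa k^2/N .
\end{equation}
Let $\zeta,\zeta'$ be independent standard normal variables. Put $\tau_\lambda\doteq(\lambda/\zeta')^2$, which has the law of the passage time of a Brownian motion to the level $\lambda$, and let
\[
D_\lambda\doteq\exp\big(\sqrt{\tau_\lambda}\,\zeta-\tau_\lambda/2\big),\qquad\Psi(\lambda)\doteq\E(1-D_\lambda)^+ .
\]
Then $\E D_\lambda=1$. Two normal laws with unit variance and means $0$ and $\sqrt v$ are at total variation distance $\Pb(|\zeta|\le\sqrt v/2)$, and $\zeta\zeta'$ has density $\mathsf K_0(|s|)/\pi$. Conditioning on $\tau_\lambda$ therefore gives
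\[
\Psi(\lambda)=\Pb(|\zeta\zeta'|\le\lambda/2)=\frac2\pi\int_0^{\lambda/2}\mathsf K_0(s)\,ds .
\]
The function $\Psi$ is continuous and increases strictly from $0$ to $1$. Since $\mathsf K_0(s)\sim\log(1/s)$ as $s\downarrow0$,
\begin{equation}\label{eq:Psi0}
\Psi(\lambda)\sim\frac\lambda\pi\log\frac1\lambda\qquad\text{as }\lambda\downarrow0 .
\end{equation}

\subsection{Limit theorem}

\begin{theorem}\label{thm:main}
Let $S=S_N\subset[N]$ be any sequence of nonempty sets, and let $N\to\infty$.
\begin{enumerate}[\upshape(a)]
\item We have $\TV(P_S,\bar P_S)-\Psi(\lambda_S)\to0$. Consequently the distance tends to $0$ if and only if $k/\sqrt N\to0$, and it tends to $1$ if and only if $k/\sqrt N\to\infty$.
\item If $k\ge N^{1/3}$, or if the data are uniform and $k\ge2$, then
\[
\TV(P_S,\bar P_S)\sim\Psi(\lambda_S).
\]
\item If $\lambda_S\to\lambda\in(0,\infty)$, then $dP_S/d\bar P_S\Rightarrow D_\lambda$ under $\bar P_S$, and the sequences $P_S$ and $\bar P_S$ are mutually contiguous.
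\end{enumerate}
\end{theorem}

\begin{remark}
For uniform data, unit circulations and fixed $k\ge2$, part (b) reads
\[
\TV(P_S,\bar P_S)\sim\frac{k(k-1)T}{2\pi}\,\frac{\log N}N .
\]
The leading term does not depend on the viscosity. Part (b) also shows that the second term in Corollary \ref{cor:poc} is of optimal order. We make no such claim for the first term: for nonuniform data and $k<N^{1/3}$, we prove convergence with a rate but do not identify the exact rate.
\end{remark}

\section{Preliminary estimates}\label{sec:prelim}

The lemmas in this section are proved in Appendix \ref{sec:app}. For $0<\eps<1/4$ let $\eta_\eps(x)=\eps^{-2}\eta(x/\eps)$, where $\eta$ is a fixed smooth radial probability density supported in the unit disc. Put $G_\eps\doteq\eta_\eps*G$ and $K_\eps\doteq\eta_\eps*K$. Part (b) of the first lemma is the representation of the kernel used in \cite{Osada86,JW}.

\begin{lemma}\label{lem:kernel}
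{\rm(a)} We have $\inf G\le G_\eps\le G+\eps^2$, $\Delta G_\eps\le1$ and $|K_\eps(x)|\le\kappa/|x|$. Also $K_\eps(x)=K(x)$ for $|x|\ge\eps$.

{\rm(b)} There are smooth matrix fields $V_\eps$ with $\|V_\eps\|_\infty\le\kappa$ and $K_\eps^p=\sum_q\partial_qV_\eps^{pq}$ for $p=1,2$.
\end{lemma}

\begin{lemma}\label{lem:collision}
Fix $\mu_1,\dots,\mu_n\in\Rb$, a smooth divergence free field $v(t,x)$, and an initial law with a bounded density on $\Tb^n$. The system
\[
dX_i=\Big[v(t,X_i)+\sum_{j\ne i}\mu_jK(X_{ij})\Big]dt+\sqrt{2\nu}\,dB_i,\qquad i\in[n],
\]
has a unique strong solution on $[0,T]$, and almost surely no collision occurs. If $(K,v)$ is replaced by $(K_\eps,\eta_\eps*v)$, the resulting path law converges to the original one in total variation as $\eps\to0$.
\end{lemma}

The next lemma is a version, for variables with different laws, of the two exponential estimates of \cite{JW}. See \cite{LLN} for an earlier probabilistic proof of the second estimate.

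\begin{lemma}\label{lem:exp}
Let $x_1,\dots,x_n$ be independent. For $a\ne b$ let $\phi_{ab}=\phi_{ab}(x_a,x_b)$ satisfy $|\phi_{ab}|\le1$ and $\E[\phi_{ab}|x_a]=0$. Then
\[
\E\exp\Big(\frac1{4n^2}\sum_a\Big(\sum_{b\ne a}\phi_{ab}\Big)^2\Big)\le\sqrt2 .
\]
If also $\E[\phi_{ab}|x_b]=0$, then $\E\exp\big(\frac1{8n}\sum_{a\ne b}\phi_{ab}\big)\le\sqrt2$.
\end{lemma}

For a probability density $\rho$ on $\Tb$ with $L^{-1}\le\rho\le L$, let $A_\rho$ be the self-adjoint operator on $L^2(\rho)$ associated with the form $\int|\nabla\varphi|^2\rho$.

\begin{lemma}\label{lem:kato}
On functions of $\rho$-mean zero, $A_\rho\ge\gamma\doteq L^{-2}$. For every such $\varphi\in H^1(\Tb)$ and every $x\in\Tb$,
\[
\int\frac{\varphi(z)^2}{|x-z|}\,\rho(z)\,dz\le\kappa\la\varphi,A_\rho^{1/2}\varphi\ra_{L^2(\rho)} .
\]
\end{lemma}

The last two lemmas are used only in Section \ref{sec:pf2}.

\begin{lemma}\label{lem:linalg}
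For $a,r\in\Rb^{2k}$ there is $\tilde a\in\Rb^{2k}$, a Borel function of $(a,r)$, with
\[
\tilde a\cdot r=0,\qquad|\tilde a|=|r|,\qquad|a-\tilde a|^2\le6\big(\big||a|^2-|r|^2\big|+|a\cdot r|\big).
\]
\end{lemma}

\begin{lemma}\label{lem:poisson}
Let $\vartheta(y)\doteq\min\{(-y)^+,1\}$, let $U(x,y)$ be its bounded harmonic extension to the half plane $x>0$, and put $U_0(x,y)\doteq U(x,y)-\vartheta(y)$. Then $|U_0(x,y)|\le\kappa x\log(2+1/x)$. If $x\le1/4$ and $|y|\le1/4$, then
\[
\Big|U_0(x,y)-\frac x\pi\log\frac1{x+|y|}\Big|\le\kappa x .
\]
\end{lemma}

\section{Proof of Theorem \ref{thm:reduce}}\label{sec:pf1}

Let $P^\eps_S$ and $Q^\eps_S$ be defined like $P_S$ and $Q_S$, with $K_\eps$ in place of $K$ in \eqref{eq:system}, in \eqref{eq:reduced} and in the definition of $v_S$. The functions $\rho_j$ and $u$ are not changed. By Lemma \ref{lem:collision} and \eqref{eq:chivar},
\[
\chi^2(P_S|Q_S)\le\liminf_{\eps\to0}\chi^2(P^\eps_S|Q^\eps_S).
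\]
We therefore fix $\eps<1/(4N)$ and prove bounds that do not depend on $\eps$. All coefficients in this section are smooth and bounded.

\subsection{Two copies of the unobserved vortices}

For $x,y\in\Tb$ and $z\in\Tb^{S^c}$ define
\[
\bar K_j(t,x,y)\doteq K_\eps(x-y)-(K_\eps*\rho_{j,t})(x),\qquad
f(t,x,z)\doteq\frac1N\sum_{j\notin S}m_j\bar K_j(t,x,z_j).
\]
For $i\in S$, the drift in the full system is the drift in the reduced system plus $f(t,x_i,z)$, where $z$ lists the positions outside $S$.

Let $X_S$ solve the mollified reduced system. Let $Z=(Z_j)_{j\notin S}$ solve the mollified equations \eqref{eq:system} with indices $j\notin S$, with the paths $X_S$ as input. Let $Z'$ be a second such solution, with the same input but with independent initial positions and Brownian motions. Put
\[
\mathcal E\doteq\exp\Big(\frac1{\sqrt{2\nu}}\sum_{i\in S}\int_0^Tf(t,X_i,Z)\cdot dB_i-\frac1{4\nu}\sum_{i\in S}\int_0^T|f(t,X_i,Z)|^2dt\Big),
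\]
and define $\mathcal E'$ in the same way from $Z'$. By Girsanov's theorem, weighting by $\mathcal E$ turns $(X_S,Z)$ into the mollified full system. Hence $dP^\eps_S/dQ^\eps_S=\E[\mathcal E|X_S]$. The Brownian motions $(B_i)_{i\in S}$ are functions of $X_S$, so $\mathcal E$ and $\mathcal E'$ are conditionally i.i.d.\ given $X_S$. A second application of Girsanov's theorem gives
\begin{equation}\label{eq:replica}
\mathcal Z\doteq1+\chi^2(P^\eps_S|Q^\eps_S)=\E[\mathcal E\mathcal E']=\hat\E\exp\Big(\int_0^TW(t,X_S,Z,Z')\,dt\Big),
\end{equation}
where
\[
W(t,x_S,z,z')\doteq\frac1{2\nu}\sum_{i\in S}f(t,x_i,z)\cdot f(t,x_i,z').
\]
Under $\hat\E$, each $X_i$ with $i\in S$ has the additional drift $f(t,X_i,Z)+f(t,X_i,Z')$.

Label the $n\doteq2N-k$ particles of $(X_S,Z,Z')$ by letters $a,b$. Each inherits the circulation $m_a$, the density $\rho_a$ and the kernel $\bar K_a$ of the vortex that it copies. Under $\hat\E$ the initial density is $\bar\rho_0$, where $\bar\rho_t\doteq\bigotimes_a\rho_{a,t}$, and particle $a$ has drift
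\begin{equation}\label{eq:drift}
F_a(t,x)=u_t(x_a)+e_a(t,x_a)+\sum_{b\ne a}w_{ab}\bar K_b(t,x_a,x_b).
\end{equation}
Here $w_{ab}=0$ if one of $a,b$ belongs to $Z$ and the other to $Z'$, and $w_{ab}=m_b/N$ otherwise. The field
\[
e_a=\eta_\eps*u-u-N^{-1}m_aK_\eps*\rho_a
\]
is divergence free and bounded by $\kappa/N$.

For a smooth positive probability density $g$ on $\Tb^n$, let $\xi_a\doteq\nabla_a\log(g/\bar\rho_t)$ and
\[
H_t(g)\doteq\int g\log(g/\bar\rho_t),\qquad I_t(g)\doteq\sum_a\int|\xi_a|^2g .
\]

\subsection{A bound for the potential}

\begin{lemma}\label{lem:form}
For all $t\le T$ and all such $g$,
\[
\Big|\int W(t,\cdot)\,g\Big|\le\kappa\,\frac kN\Big(\sqrt{I_t(g)}+I_t(g)\Big).
\]
\end{lemma}

\begin{proof}
Fix $t$, a point $x\in\Tb$ and $p\in\{1,2\}$. Write
\[
h_j(z_j)\doteq m_j\bar K_j^p(t,x,z_j),\qquad f^p=\frac1N\sum_{j\notin S}h_j .
\]
Then $h_j$ has $\rho_j$-mean zero and $|h_j(z_j)|\le\kappa/|x-z_j|$. We regard these functions as multiplication operators on $\mathcal H\doteq L^2(\bigotimes_{j\notin S}\rho_j)$. Let $A_j$ be $A_{\rho_j}$ acting in the $j$-th variable, and let $A\doteq\sum_jA_j$.

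\emph{Step 1: one copy.} We show that, for smooth $\varphi$,
\begin{equation}\label{eq:one}
|\la\varphi,f^p\varphi\ra|\le\kappa N^{-1/2}\la\varphi,(1+A)^{1/2}\varphi\ra .
\end{equation}
The proof follows the usual estimates for creation and annihilation operators. Let $\pi_j$ be the projection that integrates out $z_j$, and let $q_j\doteq1-\pi_j$. We have the Hoeffding decomposition $\mathcal H=\bigoplus_s\mathcal H_s$, where $\mathcal H_s$ is the sum of the ranges of $\prod_{j\in J}q_j\prod_{j\in S^c\setminus J}\pi_j$ over $J\subset S^c$ with $|J|=s$. The operators $A_j$ commute with each other and with these projections, and $A_j\pi_j=0$. The Cauchy--Schwarz inequality on the joint spectrum and Lemma \ref{lem:kato} give
\begin{equation}\label{eq:levels}
\sum_jA_j^{1/2}\le\sqrt s\,A^{1/2}\quad\text{and}\quad A\ge\gamma s\qquad\text{on }\mathcal H_s .
\end{equation}
Since $\pi_jh_j\pi_j=0$, we can write
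\[
Nf^p=\Gamma+\Gamma^*+\sum_jq_jh_jq_j,\qquad\Gamma\doteq\sum_j\pi_jh_jq_j .
\]
Lemma \ref{lem:kato}, applied in the variable $z_j$, shows that
\begin{equation}\label{eq:qq}
\la q_j\varphi,|h_j|q_j\varphi\ra\le\kappa\la\varphi,A_j^{1/2}\varphi\ra .
\end{equation}
By \eqref{eq:levels}, the sum of these terms over $j$ is at most $\kappa\sqrt N\la\varphi,A^{1/2}\varphi\ra$.

Next, $\int|h_j|\rho_j\le\kappa$. So the Cauchy--Schwarz inequality in $z_j$ and \eqref{eq:qq} imply $\|\pi_jh_jq_j\varphi\|^2\le\kappa\la\varphi,A_j^{1/2}\varphi\ra$. For the component $\varphi_s$ of $\varphi$ in $\mathcal H_s$ we obtain
\[
\|\Gamma\varphi_s\|^2\le N\sum_j\|\pi_jh_jq_j\varphi_s\|^2\le\kappa N\sqrt s\,\|A^{1/4}\varphi_s\|^2 .
\]
The operator $\Gamma$ maps $\mathcal H_s$ into $\mathcal H_{s-1}$, and $1+A\ge\gamma s$ on the latter space. Therefore
\[
|\la\varphi,\Gamma\varphi\ra|\le\kappa\sqrt N\sum_{s\ge1}s^{1/4}\|\varphi_{s-1}\|\,\|A^{1/4}\varphi_s\|\le\kappa\sqrt N\,\|(1+A)^{1/4}\varphi\|^2 .
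\]
This proves \eqref{eq:one}.

\emph{Step 2: two copies.} By \eqref{eq:one}, the self-adjoint operator $(1+A)^{-1/4}f^p(1+A)^{-1/4}$ has norm at most $\kappa N^{-1/2}$. Its tensor square has norm at most $\kappa/N$. Moreover,
\[
(1+A)^{1/2}\otimes(1+A)^{1/2}\le1+A\otimes1+1\otimes A .
\]
For smooth $\psi(z,z')$ let $\mathcal D(\psi)\doteq\la\psi,(A\otimes1+1\otimes A)\psi\ra$. It follows that
\begin{equation}\label{eq:two}
|\la\psi_1,(f^p\otimes f^p)\psi_2\ra|\le\frac\kappa N\prod_{l=1,2}\big(\|\psi_l\|^2+\mathcal D(\psi_l)\big)^{1/2}.
\end{equation}
Split $\psi$ into its mean and a remainder $\psi^\circ$. By \eqref{eq:levels}, $\gamma\|\psi^\circ\|^2\le\mathcal D(\psi^\circ)=\mathcal D(\psi)$. Since $f^p$ has mean zero, the form on the left of \eqref{eq:two} vanishes when both arguments are constant. Applying \eqref{eq:two} to the other three terms gives
\begin{equation}\label{eq:three}
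|\la\psi,(f^p\otimes f^p)\psi\ra|\le\frac\kappa N\big(\|\psi\|\,\mathcal D(\psi)^{1/2}+\mathcal D(\psi)\big).
\end{equation}

\emph{Step 3.} For fixed $x_S$ take $\psi=(g/\bar\rho_t)^{1/2}(x_S,\cdot,\cdot)$. Apply \eqref{eq:three} with $x=x_i$, and sum over $i\in S$ and $p$. Then integrate over $x_S$ against $\bigotimes_{i\in S}\rho_i$. The integral of $\|\psi\|^2$ is $1$, and that of $\mathcal D(\psi)$ is at most $I_t(g)/4$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Fisher information under a control}

Put $\iota\doteq0$ for uniform data and $\iota\doteq1$ otherwise. The following lemma is the entropy estimate of \cite{JW}, adapted to the drift \eqref{eq:drift} and to the presence of a control.

\begin{lemma}\label{lem:fisher}
Let $\alpha=(\alpha_a(t,x))_a$ be smooth. Let $g_t$ be the density of the diffusion on $\Tb^n$ with drift $F+\alpha$, noise $\sqrt{2\nu}\,dB$, and a smooth positive initial density $g_0$. Then
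\[
\int_0^TI_t(g_t)\,dt\le\kappa(\mathcal C+\iota),\qquad\text{where}\quad\mathcal C\doteq H_0(g_0)+\frac1{4\nu}\int_0^T\!\!\int|\alpha|^2g_t\,dx\,dt .
\]
\end{lemma}

\begin{proof}
Write $H=H_t(g_t)$ and $I=I_t(g_t)$. The forward equations for $g_t$ and $\bar\rho_t$ give
\[
\frac{dH}{dt}=-\nu I+\sum_a\int g\,\alpha_a\cdot\xi_a+\mathcal J,\qquad\mathcal J\doteq\sum_a\int g\,(F_a-u(x_a))\cdot\xi_a .
\]
The middle term is at most $\nu I/4+\nu^{-1}\int|\alpha|^2g$. As $F_a-u(x_a)$ is divergence free in $x_a$,
\[
\mathcal J=-\sum_a\int g\,(F_a-u(x_a))\cdot\nabla\log\rho_a(x_a).
\]
For uniform data this is zero. In general the fields $e_a$ contribute at most $\kappa$. For the remaining terms put
\[
\bar V_b(x,y)\doteq V_\eps(x-y)-(V_\eps*\rho_b)(x),\qquad\Theta_a\doteq\sum_{b\ne a}w_{ab}\bar V_b(x_a,x_b).
\]
We integrate by parts in $x_a$, using Lemma \ref{lem:kernel}(b) and $\nabla_a(g/\rho_a)=(g/\rho_a)\xi_a$. The remaining terms become
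\[
\sum_{a,p,q}\int g\,\Theta_a^{pq}\,\xi_a^q\,\partial_p\log\rho_a+\sum_{a\ne b}w_{ab}\int g\,\phi_{ab},\qquad
\phi_{ab}\doteq\sum_{p,q}\bar V_b^{pq}(x_a,x_b)\frac{\partial_p\partial_q\rho_a}{\rho_a}(x_a).
\]
By \eqref{eq:reg}, the first sum is at most $\nu I/4+\kappa\int g\sum_a|\Theta_a|^2$. The functions $\bar V_b$ and $\phi_{ab}$ are bounded by $\kappa$ and have $\rho_b$-mean zero in $x_b$. Also $\phi_{ab}$ has $\rho_a$-mean zero in $x_a$, since two integrations by parts produce $\operatorname{div}_x\bar K_b=0$. Finally $n|w_{ab}|\le2L$. Lemma \ref{lem:exp} and the entropy inequality $\int g\varphi\le H+\log\int e^\varphi\bar\rho_t$ therefore show that
\[
\int g\sum_a|\Theta_a|^2\le\kappa(H+1),\qquad\sum_{a\ne b}w_{ab}\int g\,\phi_{ab}\le\kappa(H+1).
\]
Altogether,
\[
\frac{dH}{dt}+\frac\nu2I\le\frac1\nu\int|\alpha|^2g+\iota\kappa(H+1).
\]
Gronwall's lemma gives $H\le\kappa(\mathcal C+\iota)$ on $[0,T]$. Integrating the last display in time proves the claim.
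\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:reduce}}

We use the control representation of the exponential moment in \eqref{eq:replica} (cf.\ \cite{BD}), which is elementary in this smooth setting. Let $h$ be the smooth positive solution of
\[
\partial_th+\nu\Delta h+F\cdot\nabla h+Wh=0,\qquad h(T,\cdot)=1 .
\]
By the Feynman--Kac formula, $\mathcal Z=\int h(0,\cdot)\bar\rho_0$. In Lemma \ref{lem:fisher} take $g_0=h(0,\cdot)\bar\rho_0/\mathcal Z$ and $\alpha=2\nu\nabla\log h$. Along the controlled diffusion, $\log h$ has drift $-W+|\alpha|^2/(4\nu)$. Since $H_0(g_0)=\int g_0\log h(0,\cdot)-\log\mathcal Z$, we get
\[
\log\mathcal Z=\int_0^T\!\!\int Wg_t\,dx\,dt-\mathcal C\le\kappa_1\frac kN\big(\sqrt{\mathcal C+\iota}+\mathcal C+\iota\big)-\mathcal C .
\]
The inequality follows from Lemmas \ref{lem:form} and \ref{lem:fisher}, with a constant $\kappa_1\ge1$ that depends only on $\nu,T,L$. If $k/N\le c\doteq1/(2\kappa_1)$, the right side is at most
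\[
2\kappa_1\iota\frac kN+\kappa_1\frac kN\sqrt{\mathcal C}-\frac{\mathcal C}2\le2\kappa_1\iota\frac kN+\frac{\kappa_1^2k^2}{2N^2}.
\]
This quantity is at most $2$, so $\mathcal Z-1\le\kappa(\iota k/N+k^2/N^2)$. Both assertions of the theorem follow. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf2}

In this section all indices range over $S$, and probabilities and expectations are taken under $\bar P_S$. We put
\[
\ell\doteq k^2/N,\qquad\delta\doteq k^{3/2}/N .
\]
Note that $\delta\le\ell$, and that $\delta\to0$ if $\ell$ stays bounded.

\subsection{The likelihood ratio of the reduced system}

Let $B=(B_i)_{i\in S}$ be the Brownian motion in \eqref{eq:mf}. Define $a=(a_i)_{i\in S}$ and $M$ by
\[
a_i\doteq\frac1{N\sqrt{2\nu}}\Big[\sum_{j\ne i}m_jK(X_{ij})-\sum_jm_j(K*\rho_j)(X_i)\Big],\qquad M_t\doteq\int_0^ta\cdot dB .
\]
Girsanov's theorem applies up to the first time at which two particles are within distance $\eps$. By Lemma \ref{lem:collision} there is no collision under $\bar P_S$ or under $Q_S$. Letting $\eps\to0$, we see that these laws are equivalent, and that
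\begin{equation}\label{eq:D}
D\doteq\frac{dQ_S}{d\bar P_S}=\exp\Big(M_T-\frac12\la M\ra_T\Big),\qquad\TV(Q_S,\bar P_S)=\E(1-D)^+ .
\end{equation}
The following proposition is proved in Section \ref{sec:pfprop}.

\begin{proposition}\label{prop:key}
{\rm(a)} If $\lambda_S\to\lambda\in(0,\infty)$, then $(M_T,\la M\ra_T)\Rightarrow(\sqrt{\tau_\lambda}\,\zeta,\tau_\lambda)$.

{\rm(b)} If $\ell\le1$, then $\TV(Q_S,\bar P_S)\le\kappa\ell\log(2/\ell)$.

{\rm(c)} If $k\ge2$ and $\ell\to0$, then $\TV(Q_S,\bar P_S)\sim\pi^{-1}\lambda_S\log(1/\lambda_S)$.
\end{proposition}

\subsection{Completing the proofs of Corollary \ref{cor:poc} and Theorem \ref{thm:main}}\label{sec:complete}

Since $\TV\le1$, Theorem \ref{thm:reduce} implies that for every $S$
\begin{equation}\label{eq:PQ}
\TV(P_S,Q_S)\le\kappa\sqrt{k/N},\qquad\text{and}\quad\TV(P_S,Q_S)\le\kappa k/N\ \text{ for uniform data}.
\end{equation}
For $\ell\le1$, Corollary \ref{cor:poc} follows from \eqref{eq:PQ} and Proposition \ref{prop:key}(b). For $\ell>1$ it is trivial.

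To prove the theorem we may pass to a subsequence and assume that $\lambda_S\to\lambda\in[0,\infty]$.

Suppose that $0<\lambda<\infty$. Then $\ell$ is bounded, by \eqref{eq:lambda}. Proposition \ref{prop:key}(a) gives $D\Rightarrow D_\lambda$. By Theorem \ref{thm:reduce}, $P_S\ll\bar P_S$ for large $N$, and
\[
\E\big|dP_S/d\bar P_S-D\big|=2\TV(P_S,Q_S)\to0 .
\]
Hence $dP_S/d\bar P_S\Rightarrow D_\lambda$, and so $\TV(P_S,\bar P_S)\to\Psi(\lambda)>0$. The variable $D_\lambda$ is positive and has mean one, so Le Cam's first lemma gives mutual contiguity. This proves all assertions in this case.

Suppose that $\lambda=\infty$. Then $k/\sqrt N\to\infty$. Fix $\theta>0$, and for large $N$ choose $S'\subset S$ with $|S'|=\lfloor\theta\sqrt N\rfloor$. Taking marginals does not increase the distance. The previous case, applied to $S'$ along subsequences, and \eqref{eq:lambda} give
\[
\liminf_{N\to\infty}\TV(P_S,\bar P_S)\ge\Psi(\theta^2/\kappa).
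\]
As $\theta$ is arbitrary, the distance tends to $1$. So does $\Psi(\lambda_S)$.

Suppose finally that $\lambda=0$. Then $\ell\to0$, and (a) follows from Corollary \ref{cor:poc}. Under either hypothesis of (b), the bounds \eqref{eq:PQ} give $\TV(P_S,Q_S)\le\kappa\ell$. This is $o(\Psi(\lambda_S))$ by \eqref{eq:lambda} and \eqref{eq:Psi0}. Thus (b) follows from Proposition \ref{prop:key}(c). \qed

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:pfprop}

\subsubsection{Reduction to a planar Brownian motion}

Define
\[
\Phi(x)\doteq\frac1{2\nu N}\sum_{i<j}\sigma_{ij}G(x_{ij}),\qquad
r_i\doteq\sqrt{2\nu}\,\nabla_i\Phi(X)=\frac1{N\sqrt{2\nu}}\sum_{j\ne i}\sigma_{ij}\nabla G(X_{ij}),
\]
and $R_t\doteq\int_0^tr\cdot dB$. Since there are no collisions, $R$ is a continuous local martingale.

Expand $|a|^2$, $|r|^2$ and $a\cdot r$, and consider the terms with two singular factors that come from the same pair. By \eqref{eq:K} and the choice of $\sigma_{ij}$, they add up to
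\[
\frac1{2\nu N^2}\sum_{i<j}(m_i^2+m_j^2)|K(X_{ij})|^2
\]
in both $|a|^2$ and $|r|^2$, and they vanish in $a\cdot r$. Since $K*\rho_j$ is bounded,
\[
\big||a|^2-|r|^2\big|+|a\cdot r|\le\frac\kappa{N^2}\Big[\sum_{i,j,l\text{ distinct}}\frac1{|X_{ij}||X_{il}|}+k\sum_{i\ne j}\frac1{|X_{ij}|}+k^3\Big].
\]
By independence and \eqref{eq:reg}, the right side has mean at most $\kappa\delta^2$. Let $\tilde a$ be given by Lemma \ref{lem:linalg}, and put $\tilde M_t\doteq\int_0^t\tilde a\cdot dB$. Then
\begin{equation}\label{eq:approx}
\E|M_T-\tilde M_T|\le\kappa\delta,\qquad\E|\la M\ra_T-\la R\ra_T|\le\kappa\delta^2 .
\end{equation}
Moreover $\la\tilde M\ra=\la R\ra$ and $\la\tilde M,R\ra=0$. By the time change theorem for conformal local martingales \cite[Chapter V, Section 2]{RY}, on an extension of the probability space we have
\begin{equation}\label{eq:DDS}
(R_t,\tilde M_t)=\big(\beta^1(\la R\ra_t),\beta^2(\la R\ra_t)\big),\qquad t\le T,
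\end{equation}
where $(\beta^1,\beta^2)$ is a standard planar Brownian motion independent of $X(0)$. Let $\tau(x)\doteq\inf\{s:\beta^1(s)=-x\}$.

We also need a second expression for $R$. As $\Delta G=1$ away from $0$, It\^o's formula gives
\begin{equation}\label{eq:Ito}
R_t=\Phi(X(t))-\Phi(X(0))-\int_0^t\Lambda(s,X(s))\,ds,
\end{equation}
where
\[
\Lambda(s,x)\doteq\frac1{2\nu N}\sum_{i<j}\sigma_{ij}\big[(u_s(x_i)-u_s(x_j))\cdot\nabla G(x_{ij})+2\nu\big].
\]
Each bracket is bounded, because $u$ is Lipschitz. Hence $|\Lambda|\le\kappa\ell$. On the other hand, the equations for $\rho_i$ and $\rho_j$, together with the distributional identity $\Delta G=1-\delta_0$, give
\[
\frac d{dt}\E G(X_{ij})=\E\big[(u_t(X_i)-u_t(X_j))\cdot\nabla G(X_{ij})\big]+2\nu\Big(1-\int\rho_{i,t}\rho_{j,t}\Big).
\]
Taking expectations in \eqref{eq:Ito}, we conclude that
\begin{equation}\label{eq:mean}
\E R_t=-\frac1N\sum_{i<j}\sigma_{ij}\int_0^t\!\!\int\rho_{i,s}\rho_{j,s}\,dx\,ds\ge-\lambda_S,\qquad\E R_T=-\lambda_S .
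\end{equation}

\subsubsection{Proof of (a)}

Here $\ell$ is bounded and $\delta\to0$. Functions of disjoint pairs are independent, and each pair meets at most $2k$ pairs. So at each time, for square integrable $\phi_{ij}=\phi_{ij}(X_i,X_j)$,
\begin{equation}\label{eq:var}
\operatorname{Var}\Big(\frac1N\sum_{i<j}\phi_{ij}\Big)\le\delta^2\max_{i<j}\E\phi_{ij}^2 .
\end{equation}
This applies to $\Lambda$, and also to $\Phi$ since $G\in L^2(\Tb)$. By \eqref{eq:Ito} and \eqref{eq:mean}, $R_T\to-\lambda$ in probability. We claim that also
\begin{equation}\label{eq:inf}
\inf_{t\le T}R_t\to-\lambda\quad\text{in probability}.
\end{equation}

Only the lower bound needs proof. Fix $\eps$, and define $\Phi_\eps$ like $\Phi$, with $G_\eps$ in place of $G$. We have $G\ge G_\eps-\eps^2$ and $\|G-G_\eps\|_{L^1}\le\eps\|\nabla G\|_{L^1}$. Hence
\[
\Phi(X(t))-\E\Phi(X(t))\ge\Phi_\eps(X(t))-\E\Phi_\eps(X(t))-\kappa\ell\eps .
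\]
Apply It\^o's formula to the smooth function $\Phi_\eps$. Its initial value and its drift are covered by \eqref{eq:var}. Its martingale part has quadratic variation at most $\kappa_\eps k(k/N)^2=\kappa_\eps\delta^2$. By Doob's inequality,
\[
\E\sup_{t\le T}\big|\Phi_\eps(X(t))-\E\Phi_\eps(X(t))\big|\le\kappa_\eps\delta .
\]
Now center each term of \eqref{eq:Ito}, and use \eqref{eq:var} for the last two terms. With \eqref{eq:mean} this yields
\[
\E\sup_{t\le T}(-\lambda_S-R_t)^+\le\kappa_\eps\delta+\kappa\ell\eps .
\]
Letting $N\to\infty$ and then $\eps\to0$ proves \eqref{eq:inf}.

By \eqref{eq:DDS} and \eqref{eq:inf}, for each $b\in(0,\lambda)$ the probability that
\[
\tau(\lambda-b)\le\la R\ra_T\le\tau(\lambda+b)
\]
tends to one. The difference of the two bounds has the law of $\tau(2b)$, which tends to $0$ as $b\to0$. Therefore $\la R\ra_T-\tau(\lambda)\to0$ in probability. By continuity of $\beta^2$, also $\tilde M_T-\beta^2(\tau(\lambda))\to0$ in probability. Since $\beta^1$ and $\beta^2$ are independent, $(\beta^2(\tau(\lambda)),\tau(\lambda))$ has the law of $(\sqrt{\tau_\lambda}\,\zeta,\tau_\lambda)$. Part (a) now follows from \eqref{eq:approx}.

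\subsubsection{Proof of (b)}

Assume $\ell\le1$. We have $\Phi\ge-\kappa\ell$ and $|\Lambda|\le\kappa\ell$. By \eqref{eq:Ito} and \eqref{eq:mean}, there is a constant $\kappa_2$, depending only on $\nu,T,L$, such that $Y_t\doteq R_t+\Phi(X(0))+\kappa_2\ell$ satisfies
\begin{equation}\label{eq:Y}
Y_t\ge\ell\ \text{ for }t\le T,\qquad\E Y_0^2+\E Y_T^2\le\kappa\ell^2,\qquad\E Y_0-\E Y_T=\lambda_S .
\end{equation}
In particular $R$ does not reach the level $-Y_0$, so $\la R\ra_T\le\tau(Y_0)$. We have $\Pb(\tau(x)>s^2)\le x/s$, and $Y_0$ is independent of $\beta^1$. It follows that, for $s>0$,
\begin{equation}\label{eq:tails}
\Pb(\la R\ra_T>s^2)\le\kappa\ell/s,\qquad\Pb(|\tilde M_T|>s)\le\kappa\ell/s .
\end{equation}
The second bound is a consequence of the first and of the inequality
\[
\Pb(|\tilde M_T|>s)\le\Pb(\la R\ra_T>s^2)+s^{-2}\E[\la R\ra_T\wedge s^2],
\]
which is obtained by stopping $\tilde M$ when its quadratic variation exceeds $s^2$.

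The function $y\mapsto(1-e^y)^+$ is $1$-Lipschitz. With $\vartheta$ as in Lemma \ref{lem:poisson},
\[
|(1-e^{y-v/2})^+-\vartheta(y)|\le(v\wedge1)+(y^2\wedge1),\qquad y\in\Rb,\ v\ge0 .
\]
By \eqref{eq:tails}, $\E[\la R\ra_T\wedge1]+\E[\tilde M_T^2\wedge1]\le\kappa\ell$. Thus \eqref{eq:D} and \eqref{eq:approx} give
\begin{equation}\label{eq:TVtheta}
\big|\TV(Q_S,\bar P_S)-\E\vartheta(\tilde M_T)\big|\le\kappa\ell .
\end{equation}
Part (b) follows, since
\[
\E\vartheta(\tilde M_T)\le\int_0^1\min\{1,\kappa\ell/s\}\,ds\le\kappa\ell\log(2/\ell).
\]

\subsubsection{Proof of (c)}

The conformal local martingale $(Y,\tilde M)$ stays in the half plane on which $U$ is bounded and harmonic. So $U(Y_t,\tilde M_t)$ is a martingale. Since $\tilde M_0=0$ and $\vartheta(0)=0$, this gives
\begin{equation}\label{eq:harm}
\E\vartheta(\tilde M_T)=\E U_0(Y_0,\tilde M_0)-\E U_0(Y_T,\tilde M_T).
\end{equation}
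Let $t\in\{0,T\}$. By \eqref{eq:Y} and \eqref{eq:tails}, the variables $Y_t/\ell$ and $\tilde M_t/\ell$ are tight, and $Y_t/\ell\ge1$. As $\ell\to0$, the second estimate of Lemma \ref{lem:poisson} shows that
\[
\frac{U_0(Y_t,\tilde M_t)}{\ell\log(1/\ell)}-\frac{Y_t}{\pi\ell}\to0\quad\text{in probability}.
\]
By the first estimate of that lemma, this difference is at most $\kappa Y_t/\ell$ in absolute value once $\ell\le1/2$. It is therefore bounded in $L^2$, and the convergence holds in $L^1$. From \eqref{eq:harm} and \eqref{eq:Y} we obtain
\[
\E\vartheta(\tilde M_T)=\frac{\lambda_S}\pi\log\frac1\ell+o\Big(\ell\log\frac1\ell\Big).
\]
For $k\ge2$, the ratio $\lambda_S/\ell$ is bounded above and away from zero by \eqref{eq:lambda}. Together with \eqref{eq:TVtheta}, this proves (c). \qed

\appendix

\section{Proofs of the lemmas in Section \ref{sec:prelim}}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:kernel}}

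(a) Lift $G$ to $\Rb^2$. The function $y\mapsto G(x+y)-|y|^2/4$ is superharmonic, and it is harmonic where $x+y\notin\mathbb Z^2$. Averaging against $\eta_\eps$ gives
\[
G_\eps(x)\le G(x)+\frac14\int|y|^2\eta_\eps(y)\,dy,
\]
with equality for $|x|\ge\eps$. This proves the upper bound on $G_\eps$ and the identity $K_\eps=K$ on that set. For $|x|<\eps$, \eqref{eq:K} gives $|K_\eps(x)|\le\kappa/\eps\le\kappa/|x|$. Finally $G_\eps\ge\inf G$ and $\Delta G_\eps=1-\eta_\eps\le1$.

(b) In coordinates $x=(x^1,x^2)\in[-\frac12,\frac12]^2$ we have $|K^1(x)|\le\kappa(1+|x^2|/|x|^2)$. Hence $\int_0^1|K^1(s,x^2)|\,ds$ is bounded uniformly in $x^2\ne0$. Put $b(x^2)\doteq\int_0^1K^1(s,x^2)\,ds$ and
\[
V^{11}(x)\doteq\int_0^{x^1}\big(K^1(s,x^2)-b(x^2)\big)\,ds,\qquad V^{12}(x)\doteq\int_0^{x^2}b(s)\,ds .
\]
These functions are bounded, and they are periodic because $K^1$ has mean zero. They satisfy $K^1=\partial_1V^{11}+\partial_2V^{12}$. Exchanging the coordinates treats $K^2$. Now take $V_\eps\doteq\eta_\eps*V$. \qed

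\subsection{Proof of Lemma \ref{lem:collision}}

We use the classical logarithmic Lyapunov function (cf.\ \cite{DP}). In this proof $C$ may depend on all the data of the lemma, but not on $\eps$.

Let $X^\eps$ solve the system with coefficients $(K_\eps,v)$. Its drift is divergence free on $\Tb^n$, so its density is bounded by $C$ at all times. Consider the nonnegative function $\Xi(x)\doteq\sum_{i<j}(G_\eps(x_{ij})-\inf G)$. Since $K_\eps\cdot\nabla G_\eps=0$ and $\Delta G_\eps\le1$, the generator applied to $\Xi$ is at most
\[
C\Big(1+\sum_{i\ne j}\frac1{|x_{ij}|}+\sum_{i,j,l\text{ distinct}}\frac1{|x_{ij}||x_{il}|}\Big),
\]
which is an integrable function. Let $T_\eps$ be the first time at which $\min_{i\ne j}|X^\eps_{ij}|\le\eps$. It\^o's formula gives $\E\,\Xi(X^\eps(T_\eps\wedge T))\le C$. On $\{T_\eps\le T\}$ we have $\Xi(X^\eps(T_\eps))\ge\frac1{2\pi}\log(1/\eps)-C$. Therefore $\Pb(T_\eps\le T)\to0$ as $\eps\to0$.

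The singular system has locally Lipschitz coefficients away from collisions, and its local solution agrees with $X^\eps$ until $T_\eps$. This proves existence, uniqueness, the absence of collisions, and convergence of the law of $X^\eps$ in total variation. Replacing $v$ by $\eta_\eps*v$ changes that law by at most $C\|v-\eta_\eps*v\|_\infty$ in total variation, by Girsanov's theorem and Pinsker's inequality. \qed

\subsection{Proof of Lemma \ref{lem:exp}}

Let $\Sigma_a\doteq\sum_{b\ne a}\phi_{ab}$. Conditionally on $x_a$, Hoeffding's lemma gives $\E e^{s\Sigma_a}\le e^{ns^2/2}$ for all real $s$. Averaging over a centered normal $s$ of variance $1/(2n)$ yields $\E\exp(\Sigma_a^2/(4n))\le\sqrt2$. Jensen's inequality for the average over $a$ proves the first claim.

For the second claim, let $J$ be a uniformly distributed subset of $[n]$. Then $\sum_{a\ne b}\phi_{ab}$ is four times the mean over $J$ of $\sum_{a\in J}\Sigma_a^J$, where $\Sigma_a^J\doteq\sum_{b\notin J}\phi_{ab}$. By Jensen's inequality it suffices to bound $\E\exp(\frac1{2n}\sum_{a\in J}\Sigma_a^J)$ for fixed $J$.

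Given $\mathcal G\doteq\sigma(x_b:b\notin J)$, the variables $\Sigma_a^J$, $a\in J$, are independent, centered and bounded by $n$. Since $e^y\le1+y+y^2$ for $|y|\le1$,
\[
\E\Big[\exp\Big(\frac1{2n}\sum_{a\in J}\Sigma_a^J\Big)\Big|\mathcal G\Big]\le\exp\Big(\frac1{4n^2}\sum_{a\in J}\E[(\Sigma_a^J)^2|\mathcal G]\Big).
\]
The right side has mean at most $\sqrt2$. This follows from the conditional Jensen inequality and the first claim, applied with $\phi_{ab}$ replaced by $0$ outside $J\times J^c$. \qed

\subsection{Proof of Lemma \ref{lem:kato}}

The spectral gap follows from the Poincar\'e inequality on $\Tb$ and the two bounds on $\rho$. The fractional Hardy inequality in $\Rb^2$ \cite{Herbst} states that
\[
\int_{\Rb^2}\frac{\varphi(z)^2}{|z|}\,dz\le\kappa\|(-\Delta)^{1/4}\varphi\|_{L^2(\Rb^2)}^2 .
\]
Applying it after multiplication by a smooth cutoff around $x$ gives
\[
\int_\Tb\frac{\varphi(z)^2}{|x-z|}\,dz\le\kappa\|\varphi\|^2_{H^{1/2}(\Tb)} .
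\]
The bound $\|\varphi\|_{H^s}\le\kappa\|(1+A_\rho)^{s/2}\varphi\|_{L^2(\rho)}$ holds for $s=0$ and $s=1$, and hence for $s=1/2$ by interpolation. On functions of mean zero, $1+A_\rho\le(1+\gamma^{-1})A_\rho$. Since $\rho\le L$, the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:linalg}}

Let $d\doteq\big||a|^2-|r|^2\big|+|a\cdot r|$. Let $r^\perp$ be obtained by rotating each planar component of $r$ through a right angle. If $|r|^2\le d$, then $|a|^2\le2d$, and $\tilde a=r^\perp$ works.

Otherwise write $a=a'+a''$, with $a'$ parallel to $r$ and $a''$ orthogonal to $r$. Then $|a'|^2=(a\cdot r)^2/|r|^2\le d$. Take $\tilde a=|r|a''/|a''|$, or $\tilde a=r^\perp$ if $a''=0$. In both cases
\[
|a-\tilde a|^2=|a'|^2+(|a''|-|r|)^2\le d+\big||a''|^2-|r|^2\big|\le3d .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:poisson}}

The Poisson formula reads
\[
U_0(x,y)=\frac x\pi\int_0^\infty\frac{\vartheta(y+t)+\vartheta(y-t)-2\vartheta(y)}{x^2+t^2}\,dt .
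\]
The numerator is at most $2(t\wedge1)$ in absolute value, which gives the first bound. Now let $x,|y|\le1/4$. The integral over $t>1/2$ is bounded. For $t\le1/2$ the numerator equals $(t-|y|)^+$, and
\[
\int_{|y|}^{1/2}\frac{t-|y|}{x^2+t^2}\,dt=\frac12\log\frac{x^2+1/4}{x^2+y^2}-\int_{|y|}^{1/2}\frac{|y|}{x^2+t^2}\,dt .
\]
The last integral lies in $[0,1]$, and the logarithmic term differs from $\log(1/(x+|y|))$ by a bounded amount. This gives the second bound. \qed

\end{document}
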